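\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\IC}{{\mathbb C}}
\newcommand{\IR}{{\mathbb R}}
\newcommand{\IT}{{\mathbb T}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\tN}{\widetilde{N}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tE}{\widetilde{E}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Cs}{C$^\ast$}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\newtheorem*{aprop}{Proposition A}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\title{\Cs-irreducible inclusions of von Neumann factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

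\begin{abstract}
An inclusion of \Cs-algebras is \Cs-irreducible if all intermediate \Cs-algebras are simple.
For II$_1$ factors with separable preduals, this is equivalent to irreducibility together with finite index.
R{\o}rdam asked whether irreducibility alone is enough for type III factors.
We characterize the \Cs-irreducible inclusions of factors with separable preduals and a normal conditional expectation by Mukohara's averaging condition, and also by a finiteness property of their continuous cores.
For subfactors of type III$_\lambda$ with $0<\lambda\leq1$, this property is finiteness of the index, so R{\o}rdam's question has a negative answer.
In type III$_0$, there are \Cs-irreducible inclusions of infinite index.
\end{abstract}
\maketitle

\section{Introduction}
Intermediate algebras measure how tightly one operator algebra sits in another.
An inclusion of factors $N\subset M$ is irreducible, i.e., $N'\cap M=\IC$, exactly when all intermediate von Neumann algebras are factors.
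By analogy, R{\o}rdam \cite{R} called a unital inclusion of \Cs-algebras \emph{\Cs-irreducible} when all intermediate \Cs-algebras are simple.
Examples come from outer actions of discrete groups on simple \Cs-algebras \cite{CS,R} and, by the work of Mukohara \cite{Mu} and Izumi \cite{I}, from minimal actions of compact groups.
(See \cite{BS,KM} for recent developments.)

Factors of type II$_1$ and III with separable preduals are simple \Cs-algebras, so the notion applies to subfactors.
Popa \cite{Po} proved that inclusions of finite index have the relative Dixmier property.
For II$_1$ factors with separable preduals he also proved the converse, and showed that the index is finite if and only if normal states of the subfactor have only normal extensions.
Combined with work of Pop \cite{P}, this shows that such an inclusion is \Cs-irreducible if and only if it is irreducible and has finite index \cite[Theorem 4.4]{R}.
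These arguments depend on the trace, and R{\o}rdam posed the following two questions.
\begin{itemize}
\item Is every irreducible inclusion of type III factors \Cs-irreducible \cite[Question 4.6]{R}?
\item Is an inclusion of factors $N\subset M$ \Cs-irreducible if and only if every nonzero projection of $M$ has finitely many conjugates by unitaries of $N$ whose supremum is $1$ \cite[Question 4.2]{R}?
\end{itemize}
To our knowledge, both have remained open.
We answer both negatively, and find the condition that does govern \Cs-irreducibility in type III.

In Section \ref{sec lf}, we introduce inclusions of \emph{locally finite index}.
The definition asks that a certain projection of trace one in the continuous core of $N$ stay finite in the core of the basic construction.
In Section \ref{sec main}, we compare this with Condition ($*$), the averaging property that Mukohara introduced to prove a Galois correspondence for compact group actions.

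\begin{thm*}[Theorem \ref{main}]
Let $N\subset M$ be an inclusion of factors with separable preduals and a faithful normal conditional expectation, where $N$ is of type {\rm II$_1$} or {\rm III}.
The following are equivalent.
\begin{itemize}
\item[(1)] The inclusion is \Cs-irreducible.
\item[(2)] The inclusion satisfies Condition $(*)$.
\item[(3)] The inclusion has the relative Dixmier property.
\item[(4)] The inclusion is irreducible, and every state of $M$ whose restriction to $N$ is normal is itself normal.
\item[(5)] The inclusion is irreducible and has locally finite index.
\end{itemize}
\end{thm*}

The restriction on the type loses nothing, since the only other simple factors with separable predual are the matrix algebras.
What (5) means depends on the flow of weights of $N$.
In type III$_\lambda$ with $0<\lambda\leq1$, locally finite index is the same as finite index (Corollary \ref{cor lambda}).
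In type III$_0$ it is strictly weaker, so Popa's converse fails there.
For an outer action of a countable group $\Gamma$ on a type III factor $N$, the inclusion of $N$ in the von Neumann crossed product is \Cs-irreducible exactly when $\Gamma$ acts integrably on the flow of weights (Corollary \ref{cor crossed}).

The implication $(2)\Rightarrow(1)$ is a lemma of Mukohara, and the proof of $(5)\Rightarrow(3)$ resembles Mukohara's method.
In \cite{Mu}, an element is approximated in norm by finitely many Fourier components and averaged into the subalgebra.
A second averaging, inside the simple subalgebra, then produces scalars.
In a von Neumann algebra the norm approximation is not available.
We use a decomposition in the continuous core.
Since the dual action scales the trace, the components of high frequency have small supports, and locally finite index lets us remove all of them with one projection in the core of $N$ (Lemma \ref{majorant}).
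This turns Marrakchi's weak averaging theorem \cite{Ma} into averaging in norm.
For the converse we follow Pop and Popa in constructing singular extensions of normal states.
In type III, a theorem of Haagerup and St{\o}rmer \cite{HS} takes the place of the trace.

A \Cs-irreducible inclusion automatically has a normal conditional expectation unless $N$ is a non-injective factor of type III$_1$ (Theorem \ref{main2}).
We do not know whether the expectation is automatic in that remaining case.
This does not affect the answers to R{\o}rdam's questions, the second of which is given in the Appendix.

\section{Preliminaries}
\subsection{Notations}
All inclusions are unital and all von Neumann algebras have separable preduals.
Unless stated otherwise, $N\subset M$ is an inclusion of factors, $N$ is of type II$_1$ or III, and $E\colon M\to N$ is a faithful normal conditional expectation.
\begin{itemize}
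\item We fix a faithful normal state $\varphi$ of $N$, which is the trace if $N$ is finite, and put $\psi:=\varphi\circ E$.
\item The factor $M$ acts on the GNS space of $\psi$, with cyclic vector $\xi$, modular conjugation $J$ and modular operator $\Delta$.
\item The projection onto $\overline{N\xi}$ is $e_N$, and $M_1:=(M\cup\{e_N\})''=JN'J$ is the basic construction.
It is a factor with $e_NM_1e_N=Ne_N$.
\item The dual operator valued weight from $M_1$ to $M$ is $\hat E$.
We have $\hat E(xe_Ny)=xy$ for $x,y\in M$, and $\Ind E:=\hat E(1)\in[1,\infty]$.
The weight $\psi_1:=\psi\circ\hat E$ has modular group $\Ad\Delta^{it}$ (see \cite{Ko} and \cite[Section 2]{ILP}).
\item For a positive self-adjoint operator $a$, we write $\chi_{>t}(a)$ for its spectral projection for $(t,\infty)$.
\item An \emph{average} is a map on $M$ of the form $x\mapsto\sum_{i=1}^nt_iu_i^*xu_i$, where the $u_i$ are unitaries of $N$, $t_i\geq0$ and $\sum_it_i=1$.
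\end{itemize}

\subsection{\Cs-irreducibility and averaging}
We use R{\o}rdam's intrinsic description of \Cs-irreducibility.

\begin{prop}[Proposition 3.7 and Remark 3.8 of \cite{R}]\label{full}
A unital inclusion $B\subset A$ of \Cs-algebras is \Cs-irreducible if and only if for every nonzero $a\in A_+$ there are $b_1,\dots,b_n\in B$ with $\sum_ib_i^*ab_i\geq1$.
In this case, $B'\cap A=\IC$.
\end{prop}

\begin{defn}[Section 4 of \cite{Mu}]
The inclusion $B\subset A$ satisfies \emph{Condition $(*)$} if some $b_0\in B_+$ of norm one has the following property.
Given $x\in A$ and $\epsilon>0$, one can find $h_1,\dots,h_n\in B$ with
\[
\Big\|\sum_ih_i^*h_i\Big\|\leq1,\quad
\Big\|\sum_ih_i^*b_0h_i\Big\|>1-\epsilon,\quad
\mathrm{dist}\Big(\sum_ih_i^*xh_i,B\Big)<\epsilon.
\]
\end{defn}

\begin{lem}[Lemma 4.1 (5) of \cite{Mu}]\label{star}
If $B$ is simple, $B\subset A$ satisfies Condition $(*)$, and there is a faithful conditional expectation from $A$ onto $B$, then $B\subset A$ is \Cs-irreducible.
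\end{lem}

As in \cite{R}, we say that $N\subset M$ has the \emph{relative Dixmier property} if for every $x\in M$ some scalar is a norm limit of averages of $x$.
The weak version of this property holds in great generality.

\begin{thm}[\cite{Ma}]\label{weak}
For an inclusion $N\subset M$ with a faithful normal conditional expectation and any $x\in M$, the $\sigma$-weak closure of the set of averages of $x$ meets $N'\cap M$.
\end{thm}

Inside $N$, we use the following.
It is Dixmier's theorem in type II$_1$, and a special case of \cite[Th\'eor\`eme 3]{HZ} in type III.

\begin{thm}\label{dixmier}
For every $b\in N$, the scalar $\varphi(b)$ is a norm limit of averages of $b$.
\end{thm}

\subsection{Continuous cores}
Our references for this subsection are \cite{CT} and \cite[Chapters X and XII]{T}.
Let $\tN\subset\tM\subset\tM_1$ be the crossed products of $N\subset M\subset M_1$ by $\Ad\Delta^{it}$.
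Write the implementing unitaries as $h^{it}$, where $h$ is a positive nonsingular operator affiliated with $\tN$.
The dual action $\theta$ satisfies $\theta_s(h)=e^{-s}h$, and its fixed point algebras are $N$, $M$ and $M_1$.
Put $T:=\int_{\IR}\theta_s\,ds$.

The canonical traces $\tau$ of $\tM$ and $\tau_1$ of $\tM_1$ are determined by $\psi\circ T=\tau(h\,\cdot\,)$ and $\psi_1\circ T=\tau_1(h\,\cdot\,)$.
The automorphism $\theta_s$ scales both by $e^{-s}$, and
\begin{equation}\label{trace}
\tau(\chi_{>t}(h)x)=t^{-1}\psi(x)\qquad(x\in M,\ t>0).
\end{equation}
Since $\psi_1=(\Ind E)\psi$ on $M_+$ and $\psi_1(xe_N)=\varphi(x)$ for $x\in N_+$, we have
\begin{equation}\label{index}
\tau_1(x)=(\Ind E)\,\tau(x)\quad(x\in\tM_+),\qquad
\tau_1(xe_N)=\tau(x)\quad(x\in\tN_+).
\end{equation}

The expectation $E$ extends to a faithful normal conditional expectation $\tE\colon\tM\to\tN$ with $e_Nxe_N=\tE(x)e_N$.
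The projection $e_N$ has central support $1$ in $\tM_1$, and $e_N\tM_1e_N=\tN e_N$.
Hence there is a $\theta$-equivariant isomorphism
\[
Z(\tN)\ni z\mapsto z'\in Z(\tM_1),\qquad z'e_N=ze_N .
\]

The restriction of $\theta$ to $Z(\tN)$ is the flow of weights of $N$.
It is ergodic.
If $N$ is of type III, it is also conservative: $T(z)$ is unbounded for every nonzero projection $z\in Z(\tN)$.
It is periodic in type III$_\lambda$ with $0<\lambda<1$, and trivial in type III$_1$.

\subsection{Unitary orbits of normal functionals}
For a normal semifinite weight $\mu$ of $M_1$, define $h_\mu$ by $\mu\circ T=\tau_1(h_\mu\,\cdot\,)$, and put
\[
\hat\mu(z):=\tau_1(z\,\chi_{>1}(h_\mu))\qquad(z\in Z(\tM_1)_+).
\]
If $\mu$ is bounded, then $\hat\mu$ is a normal functional with $\hat\mu(1)=\mu(1)$.
The main theorem of \cite{HS}, applied to $M_1$, reads as follows.

\begin{thm}[Haagerup--St{\o}rmer]\label{HS}
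For normal positive functionals $\rho,\mu$ of $M_1$, we have
\[
\inf_u\|\rho(u^*\cdot u)-\mu\|=\|\hat\rho-\hat\mu\|,
\]
where $u$ runs over the unitaries of $M_1$.
\end{thm}

We need a consequence for weights.

\begin{lem}\label{dominate}
Let $\nu$ be a faithful normal semifinite weight of $M_1$ such that $\hat\nu(z)=\infty$ for every nonzero central projection $z$ of $\tM_1$.
For every normal state $\rho$ of $M_1$ and $\epsilon>0$, there is a unitary $u\in M_1$ with
\[
\rho(u^*bu)\leq\nu(b)+\epsilon\qquad(b\in M_1,\ 0\leq b\leq1).
\]
\end{lem}
\begin{proof}
The weight $\nu$ is a countable sum of normal positive functionals.
Let $\mu_n$ be the partial sums.
Then $h_{\mu_n}$ increases to $h_\nu$ in the sense of forms, and hence converges in the strong resolvent sense.

If $k_1\leq k_2$ are positive operators affiliated with $\tM_1$, then
\[
\chi_{>1}(k_1)\wedge(1-\chi_{>1}(k_2))=0,
\]
so $\chi_{>1}(k_1)\precsim\chi_{>1}(k_2)$.
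Thus $(\hat\mu_n)_n$ is increasing.
By lower semicontinuity of $\tau_1$, we have $\lim_n\hat\mu_n(z)\geq\tau_1(zg(h_\nu))$ for every central projection $z$ and every continuous function $g$ with $0\leq g\leq1_{(1,\infty)}$.
Hence $\hat\mu_n(z)\to\infty$ whenever $z\neq0$.
In other words, the densities of the $\hat\mu_n$ on the commutative algebra $Z(\tM_1)$ increase to $\infty$ almost everywhere.
By dominated convergence, $\|(\hat\rho-\hat\mu)_+\|<\epsilon$ for some $\mu=\mu_n$.

A hermitian functional $\alpha$ satisfies $\|\alpha\|=2\|\alpha_+\|-\alpha(1)$, and we have $(\hat\rho-\hat\mu)(1)=(\rho-\mu)(1)$.
So Theorem \ref{HS} gives a unitary $u$ with $\|(\rho(u^*\cdot u)-\mu)_+\|<\epsilon$.
Since $\mu\leq\nu$, this $u$ works.
\end{proof}

\section{Inclusions of locally finite index}\label{sec lf}
From now on, we put
\[
p:=\chi_{>1}(h)\in\tN .
\]
We have $\tau(p)=1$, and the projections $\theta_s(p)=\chi_{>e^s}(h)$ decrease with $s$.
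By (\ref{index}), $\tau_1(p)=\Ind E$.
We localize this equality over the center.

\begin{defn}\label{def lf}
The inclusion $N\subset M$ has \emph{locally finite index} if $p$ is a finite projection of $\tM_1$.
Equivalently, there is an increasing sequence of projections $z_n\in Z(\tN)$ with supremum $1$ and $\tau_1(pz_n')<\infty$.
\end{defn}

Proposition \ref{normal} will show that this does not depend on $E$ or $\varphi$.
In this section we work out what the definition means in each type.

\begin{lem}\label{monotone}
Let $N$ be of type {\rm III}.
If a nonzero projection $z\in Z(\tN)$ satisfies $\theta_s(z)\leq z$ for all $s\geq0$, then $z=1$.
\end{lem}
\begin{proof}
The translates of $w:=z-\theta_1(z)$ under $\theta_k$, $k\in\IZ$, are orthogonal.
Hence $T(w)\leq1$, and $w=0$ by conservativity.
By monotonicity $z$ is then $\theta$-invariant, and $z=1$ by ergodicity.
\end{proof}

\begin{lem}\label{lambda}
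If $\Ind E<\infty$, then $N\subset M$ has locally finite index.
The converse holds if $N$ is of type {\rm III$_\lambda$} with $0<\lambda\leq1$.
\end{lem}
\begin{proof}
The first assertion follows from $\tau_1(p)=\Ind E$.
For the second, choose a nonzero central projection $z$ of $\tM_1$ with $\tau_1(pz)<\infty$, and $L>0$ such that $\theta_L$ is trivial on the center.
By ergodicity, $\int_0^L\theta_s(z)\,ds$ is a scalar $c>0$.
Using (\ref{index}), we get
\[
c\,e^{-L}\Ind E=\int_0^L\tau_1(\theta_L(p)\theta_s(z))\,ds
\leq\int_0^L\tau_1(\theta_s(pz))\,ds<\infty .\qedhere
\]
\end{proof}

\begin{lem}\label{finite}
Let $N$ be of type {\rm II$_1$}, and let $\Tr$ be the trace of $M_1$ with $\Tr(e_N)=1$.
Then $\Delta$ is affiliated with $N'\cap M_1$, and $\psi_1=\Tr(\Delta\,\cdot\,)$.
The inclusion has locally finite index if and only if $\Tr(\chi_{>t}(\Delta))<\infty$ for all $t>0$.
\end{lem}
\begin{proof}
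Since $N$ lies in the centralizer of $\psi$, the unitaries $\Delta^{it}$ commute with $N$ and $JNJ$.
The weights $\psi_1$ and $\Tr(\Delta\,\cdot\,)$ of the factor $M_1$ have the same modular group and take the value $1$ at $e_N$, so they are equal.
This modular group is inner, and therefore $\tM_1\cong L^\infty(\IR,M_1)$ with $h$ corresponding to $s\mapsto e^{s}\Delta$.
Thus $p$ corresponds to $s\mapsto\chi_{>e^{-s}}(\Delta)$, which proves the last assertion.
\end{proof}

If $\psi$ is a trace, then $\Delta=1$ and the condition says that the Jones index is finite.
The next examples show that it is weaker in general.

\begin{exa}\label{exa crossed}
Let $\alpha$ be an outer action of a countable group $\Gamma$ on a type III factor $N$.
Let $M:=N\rtimes_\alpha\Gamma$ be the von Neumann crossed product, with implementing unitaries $v_g$ and the canonical expectation.
This inclusion is irreducible and has index $|\Gamma|$.
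The automorphisms $\tilde\alpha_g:=\Ad v_g|_{\tN}$ preserve $\tau$, and their restrictions to $Z(\tN)$ form the Connes--Takesaki module of $\alpha$.
For a projection $z\in Z(\tN)$, put $F_z:=\sum_g\tilde\alpha_g(z)$, a $\Gamma$-invariant function with values in $[0,\infty]$.
We call the module \emph{integrable} if the projections $z$ with $F_z$ bounded have supremum $1$.

We claim that $N\subset M$ has locally finite index if and only if the module is integrable.
Since $\sum_gv_ge_Nv_g^*=1$, equation (\ref{index}) gives
\[
\tau_1(pz')=\sum_g\tau_1(v_g^*pv_g\,ze_N)=\sum_g\tau(\tilde\alpha_g^{-1}(p)z)=\tau(pF_z).
\]
This is finite when $F_z$ is bounded, which proves one implication.
Conversely, suppose $\tau(pF_z)<\infty$.
The central support of $p$ in $\tN$ is $1$ by Lemma \ref{monotone}, so $F_z$ is finite almost everywhere.
Hence the projections $z_m:=z\,1_{\{F_z\leq m\}}$ increase to $z$, and $F_{z_m}\leq m$.
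This proves the claim.
\end{exa}

\begin{exa}\label{exa zero}
Let $S$ be the Bernoulli shift on $\{\pm1\}^{\IZ}$ with equal weights, and consider the transformation $(w,n)\mapsto(Sw,n+w_0)$ of $\{\pm1\}^{\IZ}\times\IZ$.
It is conservative and ergodic because the simple random walk on $\IZ$ is irreducible and recurrent.
Its suspension flow is properly ergodic, so it is the flow of weights of an injective factor $N$ of type III$_0$ \cite{Kr}.

The translation $n\mapsto n+1$ commutes with this flow.
For a Krieger factor, every automorphism commuting with the flow of weights is the module of an automorphism of the factor \cite{Ha}.
Choose $\alpha\in\mathrm{Aut}(N)$ whose module is this translation.
The nonzero powers of $\alpha$ have nontrivial modules, so they are outer.
The projections $z$ given by the sets $\{n=k\}$ satisfy $F_z=1$ and have sum $1$.
By Example \ref{exa crossed}, the irreducible inclusion of type III factors $N\subset N\rtimes_\alpha\IZ$ has locally finite index, although its index is infinite.
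\end{exa}

\begin{exa}\label{exa centralizer}
Let $M$ be of type III$_\lambda$ with $0<\lambda<1$, and let $\psi$ be a faithful normal state whose modular group has period $2\pi/|\log\lambda|$.
Its centralizer $N$ is an irreducible II$_1$ subfactor, and each eigenspace
\[
M(k):=\{x\in M\mid\sigma_t^\psi(x)=\lambda^{ikt}x\text{ for all }t\}\qquad(k\in\IZ)
\]
is nonzero \cite{C}.
Since $N$ is simple, there are finitely many $m_j\in M(k)$ with $\sum_jm_jm_j^*=1$.
Then $Q_k:=\sum_jm_je_Nm_j^*$ is the spectral projection of $\Delta$ for the eigenvalue $\lambda^k$, and $\hat E(Q_k)=1$.
Hence $\Ind E=\infty$ and $\Tr(Q_k)=\lambda^{-k}$.
As $\sum_{\lambda^k>t}\lambda^{-k}<\infty$ for all $t>0$, the index is locally finite by Lemma \ref{finite}.
(See \cite{HKW} for earlier work on the relative Dixmier property in discrete crossed products.)
\end{exa}

\section{\Cs-irreducible inclusions with conditional expectations}\label{sec main}
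The first lemma is analogous to the norm approximation by finitely many Fourier components in \cite{Mu}.
It says that positive contractions of $M$ which are small for $\psi$ have majorants in $N$ which are small for $\varphi$.

\begin{lem}\label{majorant}
Suppose $N\subset M$ has locally finite index.
For every $\epsilon>0$ there is $\delta>0$ with the following property.
If $x\in M$, $0\leq x\leq1$ and $\psi(x)<\delta$, then there is $b\in N$ with
\[
0\leq b\leq1,\qquad\varphi(b)\leq\epsilon,\qquad x\leq\epsilon+2b .
\]
\end{lem}
\begin{proof}
Put $p_0:=p-\theta_1(p)$, the spectral projection of $h$ for $(1,e]$.
The projections $\theta_k(p_0)$, $k\in\IZ$, are orthogonal and have sum $1$.
Choose a projection $z\in Z(\tN)$ with
\[
\tau_1(p_0z')<\infty\quad\text{and}\quad\tau(p_0(1-z))<\epsilon/6 .
\]
On $p_0\tM p_0$, the functional $\tau_1(\,\cdot\,z')$ is bounded and normal, and $\tau$ is a faithful normal finite trace.
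So there is $\gamma>0$ such that every projection $r\in p_0\tM p_0$ with $\tau(r)<\gamma$ satisfies $\tau_1(rz')<\epsilon/6$.
Choose an integer $L\geq1$ with $e^{-L}<\gamma/2$, and put
\[
\kappa:=\frac{\epsilon}{4L},\qquad\delta:=\frac{\kappa^2\gamma}{2}.
\]

Let $x$ be as in the statement.
Let $r_1$ be the right support of $\theta_L(p)xp_0$, and let $r_2:=\chi_{>\kappa^2}(p_0x^2p_0)$.
These are projections of $p_0\tM p_0$.
The first is equivalent to a subprojection of $\theta_L(p)$, so $\tau(r_1)\leq e^{-L}$.
By (\ref{trace}), the second satisfies
\[
\tau(r_2)\leq\kappa^{-2}\tau(p_0x)\leq\kappa^{-2}\psi(x)<\gamma/2 .
\]
Thus $r:=r_1\vee r_2$ has $\tau(r)<\gamma$.

Next, we enlarge $r$ to a projection of $\tN$.
Let $q$ be the support of $\tE(r)$.
Since $\tE$ is faithful, $r\leq q\leq p_0$.
The projection $qe_N$ is the support of $e_Nre_N$, so $qe_N\precsim r$ in $\tM_1$.
Therefore
\[
\tau(qz)=\tau_1(qe_Nz')\leq\tau_1(rz')<\epsilon/6,
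\]
and hence $\tau(q)<\epsilon/3$.

Put $f_k:=\theta_k(p_0-q)$ and $f:=\sum_{k\in\IZ}f_k$.
As $f_0$ is orthogonal to $r_1$ and $r_2$, we have $f_kxf_0=0$ for $k\geq L$, and $\|xf_0\|\leq\kappa$.
The element $x$ is self-adjoint and $\theta$-invariant.
It follows that $f_kxf_l=0$ whenever $|k-l|\geq L$, and that $\|f_kxf_l\|\leq\kappa$ for all $k,l$.
So the matrix $(f_kxf_l)_{k,l}$ has at most $2L-1$ nonzero diagonals, each of norm at most $\kappa$.
This gives $\|fxf\|\leq\epsilon/2$ and
\begin{equation}\label{cut}
x\leq2fxf+2(1-f)x(1-f)\leq\epsilon+2\sum_{k\in\IZ}\theta_k(q).
\end{equation}

Finally, put
\[
b:=\int_0^1\theta_s(1-f)\,ds=T(q).
\]
This is a positive contraction of $N$, and $\varphi(b)=\tau(hq)\leq e\,\tau(q)<\epsilon$.
Applying $\theta_s$ to (\ref{cut}) and integrating over $s\in[0,1]$, we obtain $x\leq\epsilon+2b$.
\end{proof}

When the index is not locally finite, $\varphi$ has extensions which are almost orthogonal to $\psi$.

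\begin{lem}\label{orthogonal}
Suppose $N\subset M$ does not have locally finite index.
For every $\epsilon>0$ there are a normal state $\omega$ of $M$ and a projection $q\in M$ with
\[
\omega|_N=\varphi,\qquad\omega(q)\geq1-\epsilon,\qquad\psi(q)\leq\epsilon .
\]
\end{lem}
\begin{proof}
We first construct $u\in M_1$ with $u^*u\xi=\xi$ and
\begin{equation}\label{far}
\langle ye_Ny^*u\xi,u\xi\rangle\leq\epsilon^2\qquad(y\in M,\ \|y\|\leq1).
\end{equation}

Assume that $N$ is of type III.
Let $z_0\in Z(\tM_1)$ be the central support of the properly infinite part of $p$.
By hypothesis $z_0\neq0$.
For $s\geq0$ we have $\theta_s(p)\leq p$, and hence $\theta_s(z_0)\leq z_0$.
Lemma \ref{monotone} gives $z_0=1$.
So every $\theta_s(p)$ is properly infinite in $\tM_1$ and has central support $1$.

Put $\nu:=(\epsilon^2/2)\psi_1$.
Then $h_\nu=(\epsilon^2/2)h$, so $\chi_{>1}(h_\nu)$ is one of the projections $\theta_s(p)$.
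Thus Lemma \ref{dominate} applies to $\nu$ and to the vector state $\rho=\langle\,\cdot\,\xi,\xi\rangle$ of $M_1$.
It gives a unitary $u\in M_1$ such that, for every contraction $y\in M$,
\[
\langle ye_Ny^*u\xi,u\xi\rangle\leq\nu(ye_Ny^*)+\frac{\epsilon^2}{2}
=\frac{\epsilon^2}{2}\psi(yy^*)+\frac{\epsilon^2}{2}\leq\epsilon^2 .
\]

Now assume that $N$ is of type II$_1$.
By Lemma \ref{finite}, there is $t>0$ such that $Q:=\chi_{>t}(\Delta)\in N'\cap M_1$ has infinite trace.
Choose an integer $n\geq1/(t\epsilon^2)$ and a projection $f\in N$ with $\varphi(f)=1/n$.
Since $Q$ is a sum of $n$ projections equivalent to $fQ$, we have $\Tr(fQ)=\infty$.
So there is $u\in M_1$ with $u^*u=e_N$ and $uu^*\leq fQ$.
The vector state of $\xi$ on $M_1$ is $\Tr(e_N\,\cdot\,)$, and $fQ\leq t^{-1}f\Delta$.
Hence, for every contraction $y\in M$,
\[
\langle ye_Ny^*u\xi,u\xi\rangle=\Tr(uu^*ye_Ny^*)\leq t^{-1}\psi_1(fye_Ny^*f)
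\leq t^{-1}\varphi(f)\leq\epsilon^2 .
\]
This proves (\ref{far}) in both cases.

Let $\omega$ be the vector state of $Ju\xi$ on $M$.
Since $u$ commutes with $JNJ$ and $u^*u\xi=\xi$, we have $\omega|_N=\varphi$.
The vector $\zeta$ representing $\omega$ in the natural cone has the form $\zeta=(Jy^*J)Ju\xi=Jy^*u\xi$ for a partial isometry $y\in M$.
By (\ref{far}),
\[
\langle\zeta,\xi\rangle=|\langle y^*u\xi,\xi\rangle|\leq\|e_Ny^*u\xi\|\leq\epsilon .
\]
The Powers--St{\o}rmer inequality gives $\|\omega-\psi\|\geq\|\zeta-\xi\|^2\geq2-2\epsilon$.
The support $q$ of $(\omega-\psi)_+$ therefore satisfies $\omega(q)-\psi(q)\geq1-\epsilon$, as required.
\end{proof}

We say that an inclusion of von Neumann algebras $N\subset M$ has \emph{only normal extensions} if every state of $M$ with normal restriction to $N$ is normal.
For II$_1$ factors, the following is due to Popa \cite{Po}.
Irreducibility is not assumed.

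\begin{prop}\label{normal}
The inclusion $N\subset M$ has only normal extensions if and only if it has locally finite index.
\end{prop}
\begin{proof}
Suppose the index is locally finite, and let $\omega$ be a state of $M$ which is normal on $N$.
Let $(x_n)_n$ be positive contractions of $M$ decreasing to $0$.
By Lemma \ref{majorant}, $x_n\leq\epsilon_n+2b_n$, where $\epsilon_n\to0$ and the $b_n$ are positive contractions of $N$ with $\varphi(b_n)\to0$.
Then $b_n\to0$ strongly, so $\omega(x_n)\to0$.
Hence $\omega$ is normal.

Suppose the index is not locally finite.
Let $\omega_n$ and $q_n$ be given by Lemma \ref{orthogonal} for $\epsilon=2^{-n}$.
With the operator monotone function $g(t):=t/(1+t)$, put
\[
x_m:=\sup_{k\geq m}\,g(q_m+\dots+q_k).
\]
These positive contractions decrease with $m$ and satisfy $\psi(x_m)\leq2^{1-m}$, so they decrease to $0$.
On the other hand, $x_m\geq g(q_n)=q_n/2$ for all $n\geq m$.
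A weak$^*$ cluster point $\omega$ of $(\omega_n)_n$ in $M^*$ thus extends $\varphi$ and satisfies $\omega(x_m)\geq1/2$ for all $m$.
It is not normal.
\end{proof}

The next lemma is a trace-free version of an argument in the proof of \cite[Theorem 4.4]{R}.
It does not use a conditional expectation.

\begin{lem}\label{singular}
A \Cs-irreducible inclusion $N\subset M$ of factors has only normal extensions.
\end{lem}
\begin{proof}
Let $\omega$ be the singular part of a state of $M$ which is normal on $N$.
The restriction $\omega|_N$ is dominated by a normal state, so it is normal.
Let $(a_j)_j$ be strongly dense in the unit ball of $N$.
The functional $\sum_j2^{-j}\omega(a_j^*\,\cdot\,a_j)$ is singular, so it vanishes on a nonzero projection $q\in M$ \cite[Theorem III.3.8]{T}.
For every contraction $a\in N$ and every $j$,
\[
\omega(a^*qa)^{1/2}\leq\omega(a_j^*qa_j)^{1/2}+\omega((a-a_j)^*(a-a_j))^{1/2}.
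\]
The first term on the right is zero, and the second can be made arbitrarily small.
Hence $\omega(a^*qa)=0$ for all $a\in N$.
By Proposition \ref{full}, $\omega(1)=0$.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{main}
Let $N\subset M$ be an inclusion of factors with separable preduals and a faithful normal conditional expectation, where $N$ is of type {\rm II$_1$} or {\rm III}.
The following are equivalent.
\begin{itemize}
\item[(1)] The inclusion is \Cs-irreducible.
\item[(2)] The inclusion satisfies Condition $(*)$.
\item[(3)] The inclusion has the relative Dixmier property.
\item[(4)] The inclusion is irreducible and has only normal extensions.
\item[(5)] The inclusion is irreducible and has locally finite index.
\end{itemize}
\end{thm}
\begin{proof}
For $(3)\Rightarrow(2)$, take $b_0=1$ and $h_i=t_i^{1/2}u_i$.
Since $N$ is simple, $(2)\Rightarrow(1)$ is Lemma \ref{star}.
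Proposition \ref{full} and Lemma \ref{singular} give $(1)\Rightarrow(4)$, and Proposition \ref{normal} gives $(4)\Rightarrow(5)$.

It remains to show $(5)\Rightarrow(3)$, for which we average twice.
Let $x\in M$ with $\|x\|\leq1/2$.
By Theorem \ref{weak} and irreducibility, some scalar $c$ lies in the $\sigma$-weak closure of the set of averages of $x$.
This set is convex, so $c$ lies in its strong closure.
Given $\epsilon>0$, take $\delta$ from Lemma \ref{majorant}, and choose an average $\Phi_1$ such that the contraction $y:=\Phi_1(x)-c$ satisfies $\psi(y^*y)<\delta$.
Then $y^*y\leq\epsilon+2b$ for some $b\in N_+$ with $\varphi(b)\leq\epsilon$.

By Theorem \ref{dixmier}, there is an average $\Phi_2$ with $\|\Phi_2(b)\|\leq2\epsilon$.
The Kadison--Schwarz inequality gives
\[
\|\Phi_2(\Phi_1(x))-c\|^2=\|\Phi_2(y)\|^2\leq\|\Phi_2(y^*y)\|\leq5\epsilon .
\]
Since $\Phi_2\circ\Phi_1$ is an average, (3) follows.
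\end{proof}

\begin{cor}\label{cor lambda}
Let $N\subset M$ be an inclusion of factors with separable preduals and a faithful normal conditional expectation $E$, where $N$ is of type {\rm III$_\lambda$} with $0<\lambda\leq1$.
Then $N\subset M$ is \Cs-irreducible if and only if it is irreducible and $\Ind E<\infty$.
\end{cor}
\begin{proof}
Combine Theorem \ref{main} with Lemma \ref{lambda}.
\end{proof}

In particular, for an outer action of $\IZ$ on such a factor $N$, the inclusion $N\subset N\rtimes\IZ$ is an irreducible inclusion of type III factors with a non-simple intermediate \Cs-algebra.
This answers \cite[Question 4.6]{R} in the negative.

\begin{cor}\label{cor crossed}
Let $\alpha$ be an outer action of a countable group $\Gamma$ on a type {\rm III} factor $N$ with separable predual.
The inclusion of $N$ in the von Neumann crossed product $N\rtimes_\alpha\Gamma$ is \Cs-irreducible if and only if the Connes--Takesaki module of $\alpha$ is integrable.
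In particular, there is an inclusion of type {\rm III} factors which has infinite index, is \Cs-irreducible, and has the relative Dixmier property.
\end{cor}
\begin{proof}
Combine Theorem \ref{main} with Examples \ref{exa crossed} and \ref{exa zero}.
\end{proof}

These corollaries also show how Condition ($*$) behaves for minimal actions of a compact group $G$ on a factor $M$, where the index of $M^G\subset M$ is $|G|$.
If $M^G$ is of type III$_\lambda$ with $0<\lambda\leq1$, the condition holds only for finite $G$.
It does hold for the dual action of $\IT$ in Example \ref{exa zero} and for the modular action of $\IT$ in Example \ref{exa centralizer}.

\subsection{Inclusions without a given expectation}
For most factors $N$, the conditional expectation need not be assumed.

\begin{thm}\label{main2}
Let $N\subset M$ be an inclusion of factors with separable preduals.
Suppose that $N$ is of type {\rm II$_1$}, or of type {\rm III$_\lambda$} with $0\leq\lambda<1$, or injective of type {\rm III$_1$}.
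Then $N\subset M$ is \Cs-irreducible if and only if it is irreducible, admits a faithful normal conditional expectation, and has locally finite index.
\end{thm}
\begin{proof}
By Theorem \ref{main}, it suffices to construct the expectation when the inclusion is \Cs-irreducible.
By Lemma \ref{singular}, any conditional expectation onto $N$ is then normal.
It is also faithful, because its support lies in $N'\cap M=\IC$.
So we only need some conditional expectation, and this exists if $N$ is injective.

In the other cases, $N$ is generated by a semifinite subalgebra $N_0$ and a unitary $U$ normalizing $N_0$, and there is a faithful normal conditional expectation $F\colon N\to N_0$.
In type II$_1$ we take $N_0=N$ and $U=1$.
In type III$_\lambda$ with $0\leq\lambda<1$ we use the discrete decomposition \cite{C}.
Choose a faithful normal semifinite trace $\tau_0$ of $N_0$ and matrix units $(f_{ij})_{i,j\in I}$ in $N_0$ with $\sum_if_{ii}=1$, such that $f:=f_{11}$ has $\tau_0(f)=1$.
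The normal state $\varphi_f:=\tau_0(fF(\,\cdot\,)f)$ of $N$ has $fN_0f$ in its centralizer, and its GNS space is $L^2(N)f$.

Let $K$ be the set of states of $M$ extending $\varphi_f$.
It is nonempty, convex and weak$^*$ compact in $M^*$, and it lies in $M_*$ by Lemma \ref{singular}.
Hence it is weakly compact in $M_*$.
The unitary group of $fN_0f$ acts on $K$ by affine isometries, so the Ryll-Nardzewski theorem gives a fixed point $\omega$.
Define a unital completely positive map $\Psi\colon M\to B(L^2(N)f)$ by
\[
\langle\Psi(x)a\varphi_f^{1/2},b\varphi_f^{1/2}\rangle=\omega(b^*xa)\qquad(a,b\in N).
\]
On $N$ it is the left action.
A unitary $u\in fN_0f$ acts on the right by $a\varphi_f^{1/2}\mapsto au\varphi_f^{1/2}$, so the invariance of $\omega$ shows that the range of $\Psi$ commutes with this right action.

The matrix units identify $L^2(N)$ with $L^2(N)f\otimes\ell^2(I)$.
The map $\Psi(\,\cdot\,)\otimes1$ is then the identity on $N$, and its range commutes with the right action of $N_0$.
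The unital completely positive maps $M\to B(L^2(N))$ with these two properties form a nonempty convex set, compact in the point $\sigma$-weak topology.
This set is invariant under conjugation by the right action of $U$.
By the Markov--Kakutani theorem it contains a fixed point.
The range of that map commutes with the right action of $N$, so it is a conditional expectation onto $N$.
\end{proof}

\section*{Appendix}
Here we answer \cite[Question 4.2]{R}.
For II$_1$ factors, the condition on suprema of projections already follows from irreducibility.

\begin{aprop}
Let $N\subset M$ be an irreducible inclusion of {\rm II$_1$} factors with trace $\tau$, and let $q\in M$ be a nonzero projection.
If $n\tau(q)\geq1$, then there are unitaries $u_1,\dots,u_n\in N$ with $\bigvee_{j=1}^nu_jqu_j^*=1$.
\end{aprop}

An irreducible inclusion of II$_1$ factors of infinite index, with separable preduals, is not \Cs-irreducible by \cite[Theorem 4.4]{R}.
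By Proposition A, every such inclusion is a counterexample.

\begin{proof}
By induction, it suffices to find, for any projection $r\in M$, a unitary $u\in N$ with
\[
\tau(uqu^*\vee r)=\min\{1,\tau(q)+\tau(r)\}.
\]
For $y\in M$, let $\rk(y)$ be the trace of its left support.
Since
\[
\rk(y)=\sup_{t>0}\tau(yy^*(t+yy^*)^{-1}),
\]
this function is lower semicontinuous on bounded sets for $\|\cdot\|_2$.
Thus
\[
D(u):=\tau(uqu^*\vee r)=\tau(r)+\rk((1-r)uq)
\]
is lower semicontinuous on the unitary group of $N$, which is complete for $\|\cdot\|_2$.
By the Baire category theorem, $D$ has a point of continuity.
After conjugating $q$, we may assume that this point is $1$.
It is enough to show that $k:=q\wedge r$ or $l:=1-q\vee r$ is zero, because $\tau(q\vee r)=\tau(q)+\tau(r)-\tau(k)$.

Suppose both are nonzero.
The supremum of the conjugates of $k$ by unitaries of $N$ lies in $N'\cap M$, so it is $1$.
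Hence there is a self-adjoint $b\in N$ with $lbk\neq0$.
For $t>0$, the element
\[
y_t:=(1-r)e^{itb}(q-k+t^{-1}k)
\]
has the same left support as $(1-r)e^{itb}q$.
Since $(1-r)k=0$, it converges in norm, as $t\to0$, to
\[
y:=(1-r)q+i(1-r)bk .
\]
The left support of $y$ dominates that of $y(q-k)=(1-r)q$, which is $q\vee r-r$.
It is strictly larger, because $ly=ilbk\neq0$.
Therefore
\[
\liminf_{t\to0}D(e^{itb})\geq\tau(r)+\rk(y)>D(1),
\]
which contradicts the continuity of $D$ at $1$.
\end{proof}

\end{document}
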